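\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{THM}{Theorem}[subsection]
\newtheorem{LEMMA}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\theoremstyle{definition}
\newtheorem{PAR}[THM]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\BB}{\mathrm{B}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator*{\hocolim}{hocolim}

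\title{Integral Hirzebruch-Mumford proportionality at principal level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

On a smooth toroidal compactification of a Shimura variety of any principal level $N\ge3$, the canonical extensions of flat automorphic bundles have trivial Chern classes in integral cohomology. For symplectic and special unitary groups it follows that the integral cohomology ring of the compact dual embeds into that of the compactification. For every group and all but finitely many $N$, proportionality is induced by a continuous map to the compact dual. The proofs use only two of the four axioms from which H\"ormann derived the proportionality of Chern numbers.

\tableofcontents

\section{Introduction}

Let $M=\Gamma\backslash\mathbb{D}^+$ be a connected Shimura variety with group $P$, let $\Mb$ be a smooth toroidal compactification, and let $M^\vee$ be the compact dual. The canonical extension of the standard principal bundle gives a diagram
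\begin{equation}\label{dia}
\Mb\xleftarrow{\ \pi\ }B\xrightarrow{\ h\ }M^\vee ,
\end{equation}
where $\pi$ is a $P$-torsor and $h$ is equivariant. If $\mathcal E$ is an equivariant vector bundle on $M^\vee$, then $h^*\mathcal E$ descends to the {\bf automorphic vector bundle} $\Xi^*\mathcal E$ on $\Mb$. By Hirzebruch \cite{Hir} and Mumford \cite{Mum}, the Chern numbers of $\Xi^*\mathcal E$ are those of $\mathcal E$ multiplied by a constant $c$. H\"ormann \cite[Theorem 4.2.1]{Hor} proved this for abstract toroidal compactifications and reductive $P$ from four axioms: flatness (F), Torelli (T), unipotent monodromy (M) and boundary vanishing (B).

With rational coefficients more is known. The bundles $\Xi^*V$ attached to representations $V$ of $P$ have trivial Chern classes in rational cohomology \cite[Appendix B]{EV86}, which gives proportionality in all degrees. The same is conjectured in rational Chow groups \cite{EH,WZ}. It is known there for Siegel varieties \cite{EV02}, and for Hodge type in positive characteristic \cite{WZ}.

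For torsion there are bounds on the orders (see e.g.\@ \cite{Gro,MR}) and vanishing results on finite coverings. Deligne and Sullivan \cite{DS} showed that a flat bundle on a finite complex is topologically trivial if its monodromy is trivial modulo primes of two different residue characteristics. Okun \cite{Oku} deduced that a finite covering of a compact locally symmetric space maps tangentially to the compact dual. Iyer and Simpson extended the theorem of Deligne and Sullivan to canonical extensions, first for a smooth boundary by an argument of Deligne \cite[Proposition 3.2]{IS07}, and recently for normal crossings \cite[Proposition H.1]{IS26}. In this method a congruence modulo $p$ controls the primes $\ell\ne p$. Our main concern is the prime $p$ itself, in the presence of a boundary.

We work in the following generality. Let $\Mb$ be a connected smooth proper complex variety, $D$ a divisor with strict normal crossings, and $M=\Mb\setminus D$. A {\bf flat datum} is a diagram (\ref{dia}), with $P$ a connected linear algebraic group and $M^\vee$ a homogeneous space, together with a flat connection on $B$ which has logarithmic poles along $D$ and nilpotent residues. So we retain (F) and a consequence of (M). We drop (T), (B), the toroidal structure and the reductivity of $P$. If $P\subset\GL_n$ is defined over $\Q$, we say that the datum has {\bf level} $N$ if its monodromy group is conjugate in $P(\C)$ to a subgroup of $P(\Q)\cap(1+N\mathrm M_n(\Z))$. Toroidal compactifications of Shimura varieties carry flat data \cite[Section 3.6]{Hor}, with monodromy group $\Gamma$.

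\begin{THMA}
For a flat datum of level $N\ge3$ and every representation $V$ of $P_\C$,
\[ c_i(\Xi^*V)=0\quad\text{in }H^{2i}(\Mb,\Z)\quad\text{for all }i>0. \]
If $P_\C$ is a product of groups $\GL_a$, $\SL_a$, $\Sp_{2a}$ and $M^\vee$ is a flag variety, there is a ring homomorphism
\[ \theta:H^*(M^\vee,\Z)\to H^*(\Mb,\Z) \]
with $\theta(c_i(\mathcal E))=c_i(\Xi^*\mathcal E)$ for all $\mathcal E$ and $i$. For Shimura varieties it is injective.
\end{THMA}

\begin{THMB}
Fix $P\subset\GL_{n,\Q}$ and an integer $d$. There is an $m_0$ such that, for every flat datum of level $N\ge2$ with $\dim\Mb\le d$, the torsor $B$ is topologically trivial, except possibly if
\[ N=p^m\quad\text{with $p$ prime,}\quad p\le n+1,\quad m<m_0 . \]
Outside these cases there is thus a continuous map $f:\Mb\to M^\vee$ with $f^*\mathcal E\cong\Xi^*\mathcal E$, as topological bundles, for all $\mathcal E$.

For an arbitrary flat datum there is a finite \'etale covering $M'\to M$ such that the same conclusions hold on every strict normal crossings compactification of $M'$ over $\Mb$.
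\end{THMB}

The last assertion is the version of \cite[Proposition H.1]{IS26} for principal bundles. It contains H\"ormann's theorem, with $c=\deg(f)/[M':M]$.

\vspace{0.3cm}

{\bf Example 1.} Let $\Mb$ be a smooth toroidal compactification of $\mathcal A_g(N)$ with strict normal crossings boundary, and let $\lambda_i$ be the Chern classes of the Hodge bundle. For all $g$ and all $N\ge3$, the relation
\[ (1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots+(-1)^g\lambda_g)=1 \]
holds in $H^*(\Mb,\Z)$. Unless $N$ is one of finitely many powers of primes $p\le 2g+1$, the Hodge bundle is pulled back from the Lagrangian Grassmannian.

\vspace{0.3cm}

{\bf Example 2.} Level $2$ has to be excluded. The canonical bundle of an Enriques surface has monodromy $\pm1$ and nonzero $c_1$. The image of $\Gamma(2)$ in $\mathrm{PGL}_2\subset\GL_3$ is neat and of level $2$. It has $M=\mathbb P^1\setminus\{0,1,\infty\}$ and $c=-1/2$, so neither $\theta$ nor $f$ exists.

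\vspace{0.3cm}

The range of levels in Theorem A is therefore optimal. We do not know whether exceptions with $N\ge3$ really occur in Theorem B, and we prove nothing about Chow groups.

The proofs go as follows. The classifying map of $B$ factors through a category built from the unipotent subgroups of the monodromy group. If that group is embedded in a compact $p$-adic group, the $\ell$-adic classifying map is continuous for every $\ell$, including $\ell=p$. This gives Theorem B.

For a Shimura variety this category has the homotopy type of the reductive Borel-Serre compactification, and there Theorem A is \emph{false} (Proposition~\ref{RBS}). We therefore use a finer model, which remembers that the local monodromies commute. We deform it to its tangent space at the identity. A count of degrees then shows that the $i$-th prismatic Chern class vanishes to order at least $2i/3$ in the deformation parameter. The period of $\Z_p(i)$ has valuation only $i/(p-1)$, and this forces the \'etale Chern class to vanish.

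\section*{Notation}

We write $|\mathcal C|$ for the realization of a category or a (bi)simplicial set, and $X_{hG}$ for a homotopy quotient. For an algebraic group $G$ over $\C$, the space $\BB G$ is the classifying space of the Lie group $G(\C)$, and $\BB_\bullet G$ is the simplicial classifying scheme. Valuations are normalized by $v(p)=1$.

\section{A classifying space for canonical extensions}

Let $k\subset\C$ be a field, $G\subset\GL_n$ a connected closed subgroup over $k$, and $\Lambda\subset G(k)$ a subgroup.

\subsection{The orbit category}

Let $\mathcal N(k)$ be the poset of $k$-subalgebras of $\Lie G$ which consist of nilpotent matrices. We write $U,U',\dots$ for the unipotent groups with Lie algebras $\uu,\uu',\dots$. The following is a variant of the categories in \cite{OJ,COJ}.

\begin{DEF}
The category $\Or_k(\Lambda)$ has the set of objects $\mathcal N(k)$, and
\[ \Hom(\uu,\uu')=(\Lambda\cap U')\backslash\{\gamma\in\Lambda\mid\gamma\uu\gamma^{-1}\subset\uu'\}. \]
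\end{DEF}

\begin{PAR}
Left multiplication makes $\uu\mapsto U(\C)\backslash G(\C)$ a functor to right $G(\C)$-spaces. The homotopy quotients $\BB U$ of its values are contractible. We obtain a map
\[ \kappa:|\Or_k(\Lambda)|\simeq\Big(\hocolim_\uu U(\C)\backslash G(\C)\Big)_{hG(\C)}\longrightarrow\BB G, \]
natural in $(k,G,\Lambda)$. The object $0$ has automorphism group $\Lambda$, and the restriction of $\kappa$ to $\BB\Lambda$ is the usual map.
\end{PAR}

\begin{LEMMA}\label{ACYC}
If all the groups $\Lambda\cap U$ are $\ell$-divisible, then $\BB\Lambda\to|\Or_k(\Lambda)|$ is an isomorphism on $\F_\ell$-homology.
\end{LEMMA}
\begin{proof}
The comma category over $\uu$ is the groupoid of $\Lambda$ acting on $(\Lambda\cap U)\backslash\Lambda$. Its realization is $\BB(\Lambda\cap U)$, and a uniquely $\ell$-divisible nilpotent group is $\F_\ell$-acyclic. Apply the homological form of Quillen's Theorem A.
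\end{proof}

\subsection{Canonical extensions}

\begin{PAR}\label{CHARTS}
Let $B$ be a $G$-torsor on $\Mb$ with a flat logarithmic connection with nilpotent residues and monodromy in $\Lambda$. A {\bf chart} is an open subset $W\subset\Mb$ isomorphic to a polydisc in which $D$ is a union of coordinate hyperplanes. Let $J(W)$ be the set of components of $D$ meeting $W$. The charts form a basis $\mathcal W$ of contractible open sets. Hence $|\mathcal W|\simeq\Mb$ and $\hocolim_W B|_W\simeq B$ \cite[A.3.1]{HA}.

Choose a universal covering $\widetilde W$ of $W\setminus D$ and a flat section $s_W$ over $\widetilde W$ of the reduction of $B|_M$ to $\Lambda$. For $W'\subset W$, the lifts $\iota:\widetilde W'\to\widetilde W$ of the inclusion form a torsor under $\Z^{J(W)}$. Define $\gamma_\iota\in\Lambda$ by $s_{W'}=(s_W\circ\iota)\gamma_\iota$. Then $\gamma_{\iota\iota'}=\gamma_\iota\gamma_{\iota'}$. For $W'=W$ the standard deck transformations give commuting unipotent elements $T_{W,j}$, and
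\begin{equation}\label{inter}
\gamma_\iota T_{W',j}=T_{W,j}\gamma_\iota\qquad(j\in J(W')).
\end{equation}
Let $\uu_W$ be the span of the $\log T_{W,j}$. Then $W\mapsto\uu_W$, $\iota\mapsto[\gamma_\iota]$ is a functor $u:\mathcal W\to\Or_k(\Lambda)$.
\end{PAR}

\begin{PROP}\label{CLASS}
The torsor $B$ is classified by $\kappa\circ|u|$.
\end{PROP}
\begin{proof}
The section
\[ t_W=s_W\exp\Big(\sum_j\frac{\log z_j}{2\pi\sqrt{-1}}\log T_{W,j}\Big) \]
is single valued on $W\setminus D$. Since the residues are nilpotent, it extends to a frame of the associated vector bundle on $W$ \cite[II.5.2]{Del}. As $B$ is closed in the frame bundle, it extends to a section of $B|_W$.

Define $\phi_W:B|_W\to U_W(\C)\backslash G(\C)$ by $t_Wg\mapsto U_Wg$. Away from $D$ this is the map $s_Wg\mapsto U_Wg$. Hence $\phi_W=\gamma_\iota\phi_{W'}$ on a dense subset of $B|_{W'}$, and so everywhere. We get an equivariant map
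\[ \hocolim_WB|_W\to\hocolim_\uu U(\C)\backslash G(\C) \]
over $|u|$. Pass to homotopy quotients.
\end{proof}

\subsection{An algebraic model}

\begin{PAR}
For a (bi)simplicial scheme $Z$ let $\Pi_\ell(Z)$ be its $\ell$-profinite \'etale homotopy type. We use the following standard facts \cite{AM,Fri,DAG}. The cohomology of $\Pi_\ell(Z)$ with finite $\ell$-primary coefficients is \'etale cohomology. A map of $\ell$-profinite spaces is an equivalence if it is an isomorphism on $\F_\ell$-cohomology. The space $\Pi_\ell(\BB_\bullet G_\C)$ is the completion $\BB G^\wedge_\ell$. Completion preserves fibre sequences of simply connected spaces of finite type. We write $\kappa_\ell$ for the composition of $\kappa$ with $\BB G\to\BB G_\ell^\wedge$.
\end{PAR}

\begin{PAR}
The set $\mathcal N(k)$ consists of the $k$-points of a closed subvariety $\mathcal N$ of a finite union of Grassmannians. Let $\bS_{a,b}$ be the reduced $k$-scheme of tuples
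\[ \uu_0,\dots,\uu_a\in\mathcal N,\qquad g_{rs}\in G\quad(1\le r\le a,\ 0\le s\le b), \]
such that $g_{rs}\uu_{r-1}g_{rs}^{-1}\subset\uu_r$ and $g_{rs}g_{r0}^{-1}\in U_r$. These form a bisimplicial scheme $\bS$. The faces compose in the index $r$ and omit in the index $s$.

Let $S(\Lambda)\subset\bS(k)$ be defined by $g_{rs}\in\Lambda$. For fixed $a$, it is the \v Cech nerve of a surjection onto the set of $a$-simplices of $\Or_k(\Lambda)$. Hence $|S(\Lambda)|\simeq|\Or_k(\Lambda)|$.
\end{PAR}

\begin{LEMMA}\label{MODEL}
The inclusion $\BB_\bullet G\to\bS$ given by $\uu_r=0$ induces an equivalence $\BB G_\ell^\wedge\simeq\Pi_\ell(\bS_\C)$. Under it, the map $|S(\Lambda)|\to\Pi_\ell(\bS_\C)$ is $\kappa_\ell$.
\end{LEMMA}
\begin{proof}
The elements $\log(g_{rs}g_{r0}^{-1})$ make $\bS_{a,b}$ a vector bundle over $\bS_{a,0}$. So we may replace $\bS$ by $\bS_{\bullet,0}$. This is the nerve of a category in schemes, and the natural transformation $1:0\to\uu$ retracts it onto $\BB_\bullet G$.

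For the second claim we may take $k=\C$ and $\Lambda=G(\C)$, by naturality. The two maps agree on $\BB\Lambda$, hence everywhere by Lemma~\ref{ACYC}.
\end{proof}

\section{Compact monodromy groups}

In this section $k=E$ is a finite extension of $\Q_p$, and we identify $\C$ with an algebraic closure of $E$. The use of henselian rings below is inspired by Suslin \cite{Sus}. The Galois argument for torsion goes back to Grothendieck \cite{Gro}.

\subsection{Profinite families of points}

For a profinite set $X$, let $C(X,E)$ be the ring of continuous functions, and put $R(X)=C(X,E)\otimes_E\C$.

\begin{LEMMA}\label{GERMS}
The \'etale cohomology of $\Spec R(X)$ with finite constant coefficients is concentrated in degree $0$. There it consists of the locally constant functions on $X$.
\end{LEMMA}
\begin{proof}
We have $R(X)=\varinjlim C(X,E')$, where $E'$ runs over the finite extensions of $E$. The idempotents correspond to the open and closed subsets of $X$. The ring of germs at $x\in X$ is local with residue field $\C$. It is henselian, because simple roots of a polynomial depend continuously on the coefficients. Thus every \'etale covering of $\Spec R(X)$ has a section over some open and closed neighbourhood of $x$. By compactness it is refined by a finite partition of $X$. So taking global sections is exact.
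\end{proof}

\begin{PAR}\label{CONT}
If $\Lambda\subset G(E)$ is compact, then $S(\Lambda)$ is a bisimplicial profinite set. Its inclusion into $\bS(E)$ defines a morphism $\Spec C(S(\Lambda),E)\to\bS$ over $E$. By Lemma~\ref{MODEL}, $\kappa_\ell$ therefore factors through
\[ Z_\ell(\Lambda):=\Pi_\ell(\Spec R(S(\Lambda))). \]
By Lemma~\ref{GERMS}, the cohomology of $Z_\ell(\Lambda)$ with finite coefficients is computed by locally constant cochains on $S(\Lambda)$.
\end{PAR}

\subsection{Vanishing of the classifying map}

\begin{PROP}\label{PRIMETO}
If $\Lambda\subset G(E)$ is compact of pro-order prime to $\ell$, then $\kappa_\ell$ is null-homotopic.
\end{PROP}
\begin{proof}
Closed subgroups of $\Lambda$ are $\ell$-divisible. By Lemma~\ref{ACYC} it suffices to treat the restriction of $\kappa_\ell$ to $\BB\Lambda$. This factors through $\Pi_\ell(\Spec R(\Lambda^\bullet))$. The $\F_\ell$-cohomology of that space is the continuous cohomology of $\Lambda$, so it is contractible.
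\end{proof}

\begin{PROP}\label{DEEP}
Let $\Lambda_m=G(E)\cap(1+p^m\mathrm M_n(\OO_E))$. For each $d$ there is an $m$ such that $\kappa_p$ becomes null-homotopic on every CW complex of dimension $\le d$ mapping to $|\Or_E(\Lambda_m)|$.
\end{PROP}
\begin{proof}
Put $Z_m=Z_p(\Lambda_m)$.

STEP 1: The intersection of the $S(\Lambda_m)$ is the nerve of the profinite poset $\mathcal N(E)$, which has a least element. Hence $\varinjlim_mH^j(Z_m,F)=0$ for $j>0$ and all finite abelian $p$-groups $F$.

STEP 2: For $j>0$, the image of $H^j(\BB G,\Z_p)$ in $H^j(Z_m,\Z_p)$ is torsion. To see this, choose $g\in\mathrm{Gal}(\C/E)$ which fixes a splitting field of a maximal torus and whose cyclotomic character $\chi(g)$ has infinite order. The group $H^j(\BB G,\Q_p)$ embeds into the corresponding group for the torus. So it vanishes for odd $j$, and for even $j$ the element $g$ acts on it by $\chi(g)^{-j/2}$. On the other hand, $g$ acts trivially on the cochains of \ref{CONT}. The map is equivariant, which proves the claim.

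STEP 3: Suppose that $Z_m\to\BB G^\wedge_p$ lifts to the $(j-1)$-connected cover, where $j\ge2$. For $j=2$ this holds because $G$ is connected. The obstruction to the next lift is the pull-back
\[ o\in H^j(Z_m,\pi_j(\BB G)\otimes\Z_p) \]
of the fundamental class of the cover. Rationally $\BB G$ is a product of Eilenberg-MacLane spaces, so a nonzero multiple of the fundamental class extends to $\BB G$. By Step 2, $o$ is torsion.

Decompose $\pi_j(\BB G)\otimes\Z_p$ into cyclic summands. Each component of $o$ either has finite coefficients or is the Bockstein of a class in some $H^{j-1}(Z_m,\Z/p^r)$. By Step 1 it vanishes after increasing $m$. After finitely many such steps the map lifts to the $d$-connected cover.
\end{proof}

\section{Chern classes at the prime dividing the level}

Let $E/\Q_p$ be finite, with ring of integers $\OO$. We now identify $\C$ with the \emph{completed} algebraic closure $C$ of $E$. Fix $0\ne\varpi\in\OO$ with
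\begin{equation}\label{bound} v(\varpi)>\frac{3}{2(p-1)}. \end{equation}

\subsection{An integral model adapted to the boundary}

The aim of this section is the following theorem.

\begin{THM}\label{PADIC}
Let $\mathcal V$ be a vector bundle on $\Mb$ with a flat logarithmic connection with nilpotent residues. If its monodromy group lies in $1+\varpi\mathrm M_n(\OO)$, then $c_i(\mathcal V)=0$ in $H^{2i}(\Mb,\Z_p)$ for all $i>0$.
\end{THM}

\begin{PAR}
Consider the connected strata $\sigma$ defined by $D$. Let $J(\sigma)$ be the set of components of $D$ containing $\sigma$. We order the strata like cones: $\tau\le\sigma$ means $\sigma\subset\overline\tau$. The strata $\tau\le\sigma$ correspond bijectively to the subsets of $J(\sigma)$.

Apply \ref{CHARTS} with $G=\GL_n$ and $\Lambda=1+\varpi\mathrm M_n(\OO)$. Since $\sigma$ is connected, the tuples $(T_{W,j})_j$ for the charts centred on $\sigma$ are conjugate under $\Lambda$. We may therefore choose the $s_W$ such that
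\[ T_{W,j}=1+\varpi X_{\sigma,j}, \]
with commuting nilpotent matrices $X_{\sigma,j}\in\mathrm M_n(\OO)$ which depend only on $\sigma$ and $j$. For $\tau\le\sigma$ put
\[ L_{\tau\sigma}=\{g\in\mathrm M_n(\OO)\mid gX_{\tau,j}=X_{\sigma,j}g\text{ for all }j\in J(\tau)\}. \]
This is a direct summand of $\mathrm M_n(\OO)$. By (\ref{inter}) it contains an element $\gamma\equiv1\bmod\varpi$, and then $L_{\tau\sigma}=\gamma L_{\tau\tau}$. Let $H_{\tau\sigma}$ be the open subscheme of the affine space on $L_{\tau\sigma}$ where the determinant is invertible. It is smooth over $\OO$.
\end{PAR}

\begin{PAR}
Let $\mathbb W\cong\mathbb A^{n-1}$ be the group scheme of polynomials $1+w_1X+\dots+w_{n-1}X^{n-1}$, under multiplication modulo $X^n$. An element $(w^{(j)})$ of $\mathbb W^{J(\sigma)}$ acts on $H_{\tau\sigma}$ by left multiplication with $\prod_jw^{(j)}(X_{\sigma,j})$.

We obtain a strict $2$-category whose objects are the strata. For $\tau\le\sigma$, the groupoid of morphisms is the action groupoid $H_{\tau\sigma}/\!\!/\mathbb W^{J(\sigma)}$. Otherwise it is empty. Composition multiplies the matrices and the polynomials. This is well defined because elements of $H_{\tau\sigma}$ intertwine $X_{\tau,j}$ and $X_{\sigma,j}$. The double nerve is the bisimplicial smooth affine $\OO$-scheme
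\[ \bT_{a,b}=\coprod_{\sigma_0\le\dots\le\sigma_a}\ \prod_{r=1}^aH_{\sigma_{r-1}\sigma_r}\times(\mathbb W^{J(\sigma_r)})^b. \]
Each component has an $\OO/\varpi$-point at which all matrices and polynomials are equal to $1$. The structure maps preserve these {\bf base points}. Let $T^1\subset\bT(\OO)$ be the bisimplicial set of points which reduce to them.
\end{PAR}

\begin{PAR}\label{REDUCE}
Let $\uu_\sigma$ be the non-unital $E$-algebra generated by the $X_{\sigma,j}$. Then $\sigma\mapsto\uu_\sigma$ defines a morphism $\bT_E\to\bS$. By Lemma~\ref{MODEL} we get a class
\[ c_i^{\text{\'et}}\in H^{2i}(\bT_C,\Z_p(i)). \]
It is the unique class whose restriction to $(\bT_{\bullet,0})_C$ is the Chern class of the bundle given by $\bT_{\bullet,0}\to\BB_\bullet\GL_n$.

Replace each inclusion $W'\subset W$ in $\mathcal W$ by the contractible groupoid of $\Z^{J(W)}$ acting on the lifts $\iota$. The resulting $2$-category still has realization $\Mb$. Its double nerve maps to $T^1$: send a chart to the stratum of its centre, $\iota$ to $\gamma_\iota$, and the $j$-th generator of $\Z^{J(W)}$ to $1+\varpi X$ in the $j$-th factor $\mathbb W$. The induced functor $\mathcal W\to\Or_E(\Lambda)$ receives a natural transformation from $u$, given by the inclusions $\uu_W\subset\uu_\sigma$.

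By Proposition~\ref{CLASS} and Lemma~\ref{MODEL}, $c_i^{\text{\'et}}$ therefore pulls back to $c_i(\mathcal V)$. It suffices to prove that $c_i^{\text{\'et}}$ vanishes on $T^1$.
\end{PAR}

\subsection{A bound on cohomological degrees}

\begin{PAR}
Put $R=\OO_C/\varpi$, $\lf_\tau=L_{\tau\tau}\otimes R$ and $\ww=\Lie(\mathbb W)\otimes R$. The tangent spaces of $\bT_R$ at the base points form the double nerve $\mathbf t$ of a $2$-category with
\[ \Hom(\tau,\sigma)=\lf_\tau/\!\!/\ww^{J(\sigma)}\qquad(\tau\le\sigma). \]
Here $\lf_\sigma\subset\lf_\tau$, the group $\ww^{J(\sigma)}$ acts through a linear map to $\lf_\sigma$, and composition is addition.

For a finite free $R$-module $L$, let
\[ \Omega^a_{(w)}(L)=\textstyle\bigwedge^aL^\vee\otimes\mathrm{Sym}^{w-a}L^\vee \]
be the module of $a$-forms of weight $w$. It is zero for $a>w$.
\end{PAR}

\begin{LEMMA}\label{DEGREE}
We have $H^s(\mathbf t,\Omega^a_{(w)})=0$ for $s>2w$.
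\end{LEMMA}
\begin{proof}
Regard a finite free module as the presheaf which it represents on the category of such modules. Then $|\mathbf t|$ is a presheaf of spaces, and we have to compute its cohomology with coefficients in the presheaf $\Omega^a_{(w)}$.

Call $\Sigma^mL_1\wedge\dots\wedge L_r$ a {\bf good cell} if $m\le2r$. Its reduced cohomology is the $r$-th cross effect of $\Omega^a_{(w)}$, placed in degree $m$. The cross effect vanishes for $r>w$, since a monomial of weight $w$ involves at most $w$ of the modules. So a good cell has cohomology only in degrees $\le2w$. Smash products of good cells are good. We show that $|\mathbf t|_+$ has an iterated filtration whose quotients are good cells, finitely many for each $r$.

Add the strata one at a time, in an order refining $\le$. Let $\mathcal C$ be obtained from the full subcategory $\mathcal C'$ by adding $\sigma$, and put $J=J(\sigma)$. There are no morphisms from $\sigma$ to $\mathcal C'$, and the endomorphisms of $\sigma$ form the simplicial group $K=\lf_\sigma/\!\!/\ww^J$. Thus $|\mathcal C|$ is the homotopy pushout of
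\[ |\mathcal C'|\longleftarrow|\mathcal C'{\downarrow}\sigma|_{hK}\longrightarrow\BB K. \]
So $|\mathcal C|_+/|\mathcal C'|_+$ is the pointed homotopy quotient by $K$ of the cofibre $Y$ of $|\mathcal C'{\downarrow}\sigma|_+\to S^0$.

In the comma category $\mathcal C'{\downarrow}\sigma$, every object is isomorphic to some $(\tau,0)$ with $\tau<\sigma$. For $\rho\le\tau$, the space of maps $(\rho,0)\to(\tau,0)$ is the homotopy fibre of
\[ \lf_\rho/\!\!/\ww^{J(\tau)}\to\lf_\rho/\!\!/\ww^J, \]
which is the set $\ww^{J\setminus J(\tau)}$. Let $\mathcal D$ be the category obtained from the group $\ww$ by adjoining a terminal object. We have shown that the comma category is equivalent to $\mathcal D^J$ with its terminal object removed. Its realization is the join of $|J|$ copies of $\BB\ww$. Therefore $Y=(\Sigma\BB\ww)^{\wedge J}$. For $J=\emptyset$ this is the good cell $S^0$.

The bar filtration of the pointed homotopy quotient has the quotients $(\Sigma K)^{\wedge e}\wedge Y$ for $e\ge0$. The skeleta of $\Sigma\BB\ww$ have the quotients $\Sigma^{b+1}\ww^{\wedge b}$ for $b\ge1$. Finally, $\Sigma K$ has a filtration with the quotients
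\[ \Sigma\lf_\sigma,\qquad\Sigma^{b+1}(\ww^J)^{\wedge b},\qquad\Sigma^{b+1}\lf_\sigma\wedge(\ww^J)^{\wedge b}\qquad(b\ge1). \]
All these cells are good and have $r\ge1$, which also gives the required finiteness.
\end{proof}

\subsection{Prismatic Chern classes}

\begin{PAR}
Let $(A,(\xi))$ be the perfect prism with $A=W(\OO_C^\flat)$ and $A/\xi=\OO_C$. We trivialize the Breuil-Kisin twist $A\{1\}$. We use the following results.
\begin{itemize}
\item[(P1)] For a bounded prism $A'$ over $A$ and a $p$-completely smooth $A'/\xi$-algebra $S$, prismatic cohomology $\Delta_{S/A'}$ is a $(p,\xi)$-complete complex. It is functorial in the pair and commutes with completed base change in $A'$. There are natural isomorphisms $H^a(\Delta_{S/A'}/\xi)\cong\Omega^a_{S/(A'/\xi)}$. See \cite[Theorem 1.8]{BS}.
\item[(P2)] The syntomic complexes $\Z_p(i)$ are Zariski sheaves on schemes. On smooth $\OO$-schemes they map naturally to the \'etale cohomology of the geometric generic fibre, and to the prismatic cohomology over $A$ of the completed base change to $\OO_C$. They carry Chern classes which lift the \'etale ones. See \cite[Sections 7.4, 8.3, 8.4, 9.2]{BL}.
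\item[(P3)] The syntomic complex of $\OO_C$ is the Tate module $\Z_p(i)$ in degree $0$. Its map to $A$ sends a generator to a unit times $(q-1)^i$, where $q=[(\zeta_p,\zeta_{p^2},\dots)]$. See \cite[Theorem 9.4]{BS} and \cite[Sections 2.6, 7.5]{BL}. The image of $q-1$ in $\OO_C^\flat$ has valuation $1/(p-1)$.
\end{itemize}
\end{PAR}

Step 1 below uses the homotopy invariance of $K$-theory, as \cite{IS07} does for regulator classes. Steps 2 and 3 are an explicit form of the filtered prismatic cohomology of \cite{AKN}.

\begin{proof}[Proof of Theorem~\ref{PADIC}]
Fix $i>0$ and put $j=\lceil2i/3\rceil$. By (\ref{bound}),
\begin{equation}\label{ineq} 3(j-1)<2i\qquad\text{and}\qquad j\,v(\varpi)>\frac i{p-1}. \end{equation}

STEP 1: \emph{A syntomic lift of $c_i^{\text{\'et}}$.} The scheme $\bT_{a,b}$ is an affine space over each component of the regular scheme $\bT_{a,0}$. So restriction from $\bT$ to $\bT_{\bullet,0}$ is an equivalence on $K$-theory spaces, and the bundle on $\bT_{\bullet,0}$ extends to a $K$-theory class on $\bT$.

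The universal syntomic Chern class defines a map from $\BB\GL$ to the sheaf of infinite loop spaces given by $\Z_p(i)[2i]$. It factors through the plus construction. After Zariski sheafification it gives a map on $K$-theory; this is Gillet's construction \cite{Gil}. We obtain
\[ c_i^{\mathrm{syn}}\in H^{2i}(\bT,\Z_p(i)). \]
Its \'etale realization is $c_i^{\text{\'et}}$, by the uniqueness in \ref{REDUCE}.

STEP 2: \emph{Deformation to the tangent space.} Choose $\varpi^\flat\in\OO_C^\flat$ such that $[\varpi^\flat]$ maps to $\varpi\in A/\xi$. Let $A'$ be the $(p,\xi)$-completion of
\[ A[z,t]/(zt-[\varpi^\flat],\,z^j),\qquad\delta(z)=\delta(t)=0. \]
As an $A$-module it is a completed direct sum of modules $A/[\varpi^\flat]^e$ with $1\le e\le j$. These have no $p$-torsion and no $\xi$-torsion, and $A'/\xi$ is killed by $\varpi^j$. So $A'$ and $A/[\varpi^\flat]^j$ are bounded prisms.

Each component of $\bT_{a,b}$ is open in an affine space with coordinates $y=(y_1,y_2,\dots)$. Let $y^0$ be an $\OO$-point lifting its base point. Consider the Rees algebra
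\[ \OO_C[z,t,x]/(zt-\varpi)\ \subset\ \OO_C[y,z^{\pm1}],\qquad t=\varpi/z,\quad x=(y-y^0)/z, \]
graded by $\deg x=\deg t=1$ and $\deg z=-1$. It is independent of $y^0$, and functorial for polynomial maps which preserve the base points. Modulo $z^j$ it is a polynomial ring over $A'/\xi$ in which the determinants are invertible.

We obtain a bisimplicial smooth $A'/\xi$-scheme $\widetilde\bT$ with a map to $\bT$. Its reduction modulo $(z,t)$ is $\mathbf t$. Let $\mathcal K$ be the total complex of $\Delta_{\widetilde\bT/A'}$, and let $\widetilde c\in H^{2i}(\mathcal K)$ be the image of $c_i^{\mathrm{syn}}$.

STEP 3: \emph{The class $\widetilde c$ vanishes.} Let $A'\langle\lambda^{\pm1}\rangle$ be the completed Laurent polynomial ring, with $\delta(\lambda)=0$. The substitution
\[ z\mapsto\lambda^{-1}z,\qquad t\mapsto\lambda t,\qquad x\mapsto\lambda x \]
is a map of prisms and of algebras over them. By (P1) it induces a map from $\Delta_{\widetilde\bT/A'}$ to its base change to $A'\langle\lambda^{\pm1}\rangle$. Taking the coefficient of $\lambda^0$ gives an $A$-linear endomorphism $\varepsilon$ of the bicosimplicial complex $\Delta_{\widetilde\bT/A'}$. It fixes $\widetilde c$, because the substitution fixes $y$. On the cohomology modules $\Omega^a$ of the reduction modulo $\xi$, it is the projection to degree $0$.

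Let $\mathcal K^0$ be the derived inverse limit of $\cdots\xrightarrow{\varepsilon}\mathcal K\xrightarrow{\varepsilon}\mathcal K$. It is $\xi$-complete, and $\widetilde c$ lifts to $H^{2i}(\mathcal K^0)$ by the Milnor sequence. Since $\varepsilon$ is idempotent on $\Omega^a$, there is a spectral sequence
\[ H^s(\widetilde\bT,(\Omega^a)_{\deg0})\ \Longrightarrow\ H^{s+a}(\mathcal K^0/\xi). \]
Filter $(\Omega^a)_{\deg0}$ first by powers of $z$ and then by powers of $t$. The quotients are the bicosimplicial modules
\[ z^et^{e-w}\,\Omega^a_{(w)}(\mathbf t),\qquad0\le w\le e<j. \]
By Lemma~\ref{DEGREE} they contribute only in degrees $s+a\le3w\le3(j-1)$. By derived Nakayama, $\mathcal K^0$ has no cohomology above degree $3(j-1)$. The first inequality of (\ref{ineq}) gives $\widetilde c=0$.

STEP 4: \emph{Evaluation at points.} Consider the map of prisms
\[ A'\to A/[\varpi^\flat]^j,\qquad t\mapsto1,\quad z\mapsto[\varpi^\flat]. \]
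A point $y\in T^1$ gives an $\OO_C/\varpi^j$-point of $\widetilde\bT$ over it, by $x\mapsto(y-y^0)/\varpi$. This is evaluation of the Rees algebra at $y$ and $z=\varpi$, so it is compatible with all structure maps. By functoriality and Step 3, the restriction of $c_i^{\text{\'et}}$ to $T^1$ lies in the kernel of the map
\[ H^{2i}(T^1,\Z_p(i))\to H^{2i}(T^1,A/[\varpi^\flat]^j) \]
induced by (P3).

The module $A/[\varpi^\flat]^j$ is $p$-complete and has no $p$-torsion. By the second inequality of (\ref{ineq}), the element $(q-1)^i$ is nonzero in it modulo $p$. So it is part of a topological $\Z_p$-basis, and $\Z_p(i)\to A/[\varpi^\flat]^j$ is a split injection. The kernel above is therefore zero, and the theorem follows from \ref{REDUCE}.
\end{proof}

\section{Hirzebruch-Mumford proportionality}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
Since $N\ge3$, it is divisible by a number $\varpi$ which is an odd prime $p$ or is $4$. In the second case put $p=2$. Then (\ref{bound}) holds.

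The representation $V$ is defined over a number field, and is a subquotient of a sum of tensor products of the defining representation and its dual. Over a $p$-adic completion $E$ of that field it inherits a lattice on which the monodromy is trivial modulo $\varpi$. By Theorem~\ref{PADIC}, the classes $c_i(\Xi^*V)$ vanish with $\Z_p$-coefficients.

The closure of the monodromy group in $P(\Q_p)$ is a pro-$p$ group. By Propositions~\ref{CLASS} and~\ref{PRIMETO}, the classes vanish with $\Z_\ell$-coefficients for all $\ell\ne p$. Since $H^{2i}(\Mb,\Z)$ is finitely generated, they vanish integrally.

For the groups in the second assertion, $H^*(\BB P,\Z)$ is a polynomial ring on Chern classes of representations. The Serre spectral sequence of $M^\vee\to(M^\vee)_{hP}\to\BB P$ is concentrated in even degrees. Hence
\[ H^*(M^\vee,\Z)=H^*((M^\vee)_{hP},\Z)/(H^{>0}(\BB P,\Z)). \]
By the first assertion, pull-back along $\Mb\simeq B_{hP}\to(M^\vee)_{hP}$ factors through this quotient. This defines $\theta$. For a Shimura variety $c\ne0$, so $\theta$ is injective in top degree. By Poincar\'e duality on $M^\vee$ it is injective in all degrees.
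\end{proof}

\begin{proof}[Proof of Theorem B]
A map from a finite complex to a simply connected space of finite type is null-homotopic if it is so after $\ell$-completion for every $\ell$ \cite[Theorem 3.2]{Sul}. We check this for the map of Proposition~\ref{CLASS}.

If $N$ has a prime factor $p\ne\ell$, apply Proposition~\ref{PRIMETO} over $\Q_p$. There remains the case $N=p^m$, $\ell=p$. If $p>n+1$, choose a prime $r$ which is a primitive root modulo $p$. Then $p$ divides none of $r-1,\dots,r^n-1$. So $\GL_n(\Z_r)$ has pro-order prime to $p$, and Proposition~\ref{PRIMETO} applies over $\Q_r$. For each of the finitely many $p\le n+1$, apply Proposition~\ref{DEEP} in dimension $2d$. This gives $m_0$.

If $s$ is a continuous section of $B$, put $f=h\circ s$. Then
\[ f^*\mathcal E=s^*h^*\mathcal E\cong s^*\pi^*\Xi^*\mathcal E=\Xi^*\mathcal E. \]

For an arbitrary flat datum the monodromy group $\Gamma$ is finitely generated. So $\Gamma\subset\GL_n(R)$ for a finitely generated ring $R\subset\C$ over whose fraction field $P$ is defined. By \cite{Cas}, $R$ embeds into some $\Z_p$. Extend the embedding to an isomorphism $\C\cong\overline\Q_p$. Let $M'$ be the covering given by $\Gamma\cap\Lambda_m$, with $m$ as in Proposition~\ref{DEEP} for the dimension $2\dim M$. The pull-back of $B$ to a compactification of $M'$ again has nilpotent residues. Now apply Proposition~\ref{PRIMETO} for $\ell\ne p$ and Proposition~\ref{DEEP} for $\ell=p$.
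\end{proof}

\subsection{The reductive Borel-Serre compactification}

The proof of Theorem B applies to every finite complex mapping to the orbit category. We now show that on this category each prime power $N\ge3$ is an exception for some group, and that Theorem A fails.

\begin{PROP}\label{RBS}
Let $N=p^m\ge3$, and let $\Gamma\subset\Sp_{2g}(\Z)$ be the principal congruence subgroup of level $N$. Then $|\Or_\Q(\Gamma)|$ has the weak homotopy type of the reductive Borel-Serre compactification of $\mathcal A_g(N)$. For large $g$, the vector bundle on it given by $\kappa$ and the standard representation is not stably trivial. If $N=p$ and $g$ is large, its class $c_{p-1}$ is nonzero modulo $p$.
\end{PROP}
\begin{proof}
STEP 1: Let $\mathcal R\subset\mathcal N(\Q)$ consist of the nilpotent radicals of parabolic subalgebras. By \cite{OJ}, the full subcategory of $\Or_\Q(\Gamma)$ on $\mathcal R$ has the homotopy type of the reductive Borel-Serre compactification. Its comma category under $\uu$ is equivalent to the poset $\mathcal R_{\ge\uu}$. We show by descending induction on $\dim\uu$ that this poset is contractible, following Bouc's argument for finite groups.

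This is clear if $\uu\in\mathcal R$. Otherwise $\mathcal R_{\ge\uu}\simeq\mathcal N(\Q)_{>\uu}$, by induction and Quillen's Theorem A. By \cite[Section 3]{BT}, the unipotent radical $\widehat U$ of the normalizer of $U$ is strictly larger than $U$. The chain
\[ U'\supset N_{U'}(U)\subset N_{U'}(U)\widehat U\supset\widehat U \]
contracts $\mathcal N(\Q)_{>\uu}$. This proves the first assertion.

STEP 2: Let $\Gamma_n\subset\SL_n(\Z)$ be the principal congruence subgroup of level $N$. Put $O_n=\Or_\Q(\Gamma_n)$, for $G=\SL_n$, and $O=\varinjlim O_n$. We claim that conjugation by $\SL(\Z)$ is trivial on $H_*(|O|)$.

The inclusion $O_n\to O_{n+1}$ has a natural transformation to the functor
\[ \uu\mapsto\uu\oplus\langle E_{1,n+1},\dots,E_{n,n+1}\rangle. \]
Conjugation by $1+E_{r,n+1}$ leaves this functor unchanged. Indeed, it fixes the objects, and its commutators with $\Gamma_n$ lie in $\Gamma_{n+1}$ and in the added unipotent group. The same holds with rows in place of columns. These elementary matrices generate $\SL_{n+1}(\Z)$, which proves the claim.

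STEP 3: Define $\widetilde O$ like $O$, but allow morphisms represented by arbitrary elements of $\SL(\Z)$, still taken modulo the groups $\Gamma_n\cap U'$. There is a fibre sequence
\[ |O|\to|\widetilde O|\to\BB\SL(\Z/N). \]
By Step 2 it remains one after $p$-completion \cite[II.5.1]{BK}. The map $\kappa$ extends to $|\widetilde O|$ through $\Or_\Q(\SL(\Z))$. The object $0$ gives a map $\BB\SL(\Z)\to|\widetilde O|$.

Let $j\ge4$, and let $x\in K_j(\Z;\Z/p^e)$ be a class which vanishes in $K_j(\Z/N;\Z/p^e)$. It follows that the image of $x$ in $\pi_j(\BB U;\Z/p^e)$, where $U$ now denotes the infinite unitary group, comes from $\pi_j(|O|^\wedge_p;\Z/p^e)$.

STEP 4: Under $\SL_g\to\Sp_{2g}$ the standard representation becomes $V\oplus V^\vee$. If $4\mid j$, this operation doubles the image of $x$.

Take $e=2$. The Moore spectrum $\mathbb S/p^2$ has a self-map of positive degree which is an isomorphism on $K$-theory, and inverting it is $K(1)$-localization \cite{Ada,Bou}. Its powers give classes in $K_j(\Z;\Z/p^2)$ which generate $\pi_j(\BB U;\Z/p^2)$. High powers vanish in the $K$-theory of $\Z/p^m$, since $L_{K(1)}K(\Z/p^m)=0$ \cite{BCM}. As $2\ne0$ in $\Z/p^2$, the map $|O|\to\BB U^\wedge_p$ given by $V\oplus V^\vee$ is essential. There are no phantom maps into a profinite completion \cite{Sul}. So the map is essential on $|O_g|$ for large $g$, and hence on $|\Or_\Q(\Gamma)|$.

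If $N=p$, then $p$ is odd. Take $e=1$, $j=2p-2$, and let $x$ be the class of Adams' self-map of $\mathbb S/p$. By Quillen's computation, $K_j(\F_p;\Z/p)=0$. The class $c_{p-1}$ takes the value $\pm(p-2)!$ on a generator of $\pi_{2p-2}(\BB U)$. Since $2(p-2)!$ is prime to $p$, the class $c_{p-1}(V\oplus V^\vee)$ is nonzero in $H^{2p-2}(|O|,\F_p)$. It is therefore nonzero on $|O_g|$ for large $g$.
\end{proof}

\end{document}
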